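\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Expect}{\mathbb{E}}
\newcommand{\Podd}{\mathbb{P}^{\mathrm{odd}}}
\newcommand{\Eodd}{\mathbb{E}^{\mathrm{odd}}}
\newcommand{\Disc}{\mathbb{D}}
\newcommand{\Omdel}{\Omega_\delta}
\newcommand{\Arm}{\mathcal{A}_\sigma}
\DeclareMathOperator{\rad}{rad}

\title{Critical percolation: the exact amplitude of the five-arm probability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the constant in the five-arm probability of critical site
percolation on the triangular lattice. For each cyclic sequence of five
colors, not all equal, the probability that a site $z$ has five disjoint arms
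of these colors to the boundary of a Jordan domain is asymptotic to
$\frac{15\sqrt3}{4\pi}\,\delta^2/\rad(z)^2$, where $\delta$ is the mesh and
$\rad$ the conformal radius. The proof rests on an exact lattice version of
Liouville's equation for the expected number of interfaces enclosing a point.
\end{abstract}

\section{Introduction}

Much of the geometry of critical planar percolation is encoded in the
probabilities of arm events. When the $j$ arms are not all of one color, these
were predicted to decay with exponent $(j^2-1)/12$, see \cite{ADA}. For site
percolation on the triangular lattice this was proved in \cite{SW}, as a
consequence of conformal invariance \cite{Smirnov}. Five arms play a special
role: a counting argument gives the order of magnitude $R^{-2}$ of their
probability at distance $R$ \cite{KSZ,Nolin}, and many a priori estimates
start from this bound.

Schramm \cite{Schramm} asked for estimates of arm probabilities that go beyond
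the exponents. Ratio limit theorems were obtained in \cite{GPS}, and Du, Gao,
Li and Zhuang \cite{DGLZ} proved asymptotics of the form
$C_jR^{-(j^2-1)/12}$ for polychromatic arm events. These proofs use couplings
between scales, which give the existence of the amplitude $C_j$ but not its
value. The difficulty is that the arms start from a single site, so that the
amplitude involves every scale down to the mesh.

Here we compute the five-arm amplitude, for every non-constant color sequence,
every Jordan domain and every position of the site. We show that, up to
negligible six-arm events, the five-arm probability is a constant multiple of
the discrete Laplacian of an observable: the expected number of interfaces
that enclose a point. This observable behaves like the logarithm of the
conformal radius, and the lattice identity turns into Liouville's equation.

Exact lattice equations for expected numbers of cluster boundaries were first
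obtained by Hongler and Smirnov \cite{HS}, by color switching. We use the
representation of color switching by loop configurations with defects, due to
Khristoforov and Smirnov \cite{KS}, and a way of counting loops in the
presence of defects taken from \cite{OpenAI}. The logarithmic form of the
limit is Werner's restriction formula \cite{Werner}. What we add is the
evaluation of the Laplacian in a domain with boundary
(Proposition~\ref{liouville}) and the constants that follow from it.

\section{Notation and Setup}

\subsection{Graph and Model}

We represent sites as faces of the honeycomb lattice, scaled so that the
centers of adjacent hexagons are at distance $\delta$. Hexagons are colored
black or white independently, with probability $\frac12$ each. When a function
is evaluated, a hexagon stands for its center and an edge for its midpoint. We
write $D(x,r)$ for the open disc of center $x$ and radius $r$, and
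$\Disc=D(0,1)$.

A \emph{discrete domain} is a finite union of closed hexagons that is
homeomorphic to a closed disc. Discrete domains $\Omdel$ \emph{approximate} a
bounded Jordan domain $\Omega$ if, for every compact $K\subset\Omega$ and every
open $U\supset\bar\Omega$, we have $K\subset\Omdel\subset U$ for small
$\delta$. The \emph{conformal radius} of $\Omega$ at $z$ is
$\rad(z,\Omega)=|\Phi'(0)|$, where $\Phi:\Disc\to\Omega$ is conformal and
$\Phi(0)=z$.

Let $f$ be an \emph{inner} hexagon of $\Omdel$, meaning that $f$ and its six
neighbors belong to $\Omdel$. An \emph{arm} is a simple path of hexagons of
$\Omdel$, all of one color and different from $f$, going from a neighbor of
$f$ to a hexagon with an edge on $\partial\Omdel$. Let $\sigma$ be one of the
six cyclic sequences of five colors that are not constant. The
\emph{five-arm event} $\Arm(f,\Omdel)$ is the existence of five disjoint arms
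whose colors, read counterclockwise around $f$, form $\sigma$. It does not
depend on the color of $f$.

\subsection{Observables}

An edge is \emph{occupied} if the two hexagons that share it have different
colors. In the whole plane the occupied edges almost surely form disjoint
cycles, which we call \emph{loops}. Let $x$ be the midpoint of an edge and let
$y$ be another midpoint or $\infty$. A loop $L$ \emph{separates} $x$ from $y$
if every path of the honeycomb lattice from $x$ to $y$ meets $L$. We use three
expectations:
\begin{itemize}
\item $H_\delta(x)$, the expected number of loops contained in the interior of
$\Omdel$ that separate $x$ from $\infty$;
\item $h_\delta(r)$, the same quantity with $D(x,r)$ in place of the interior
of $\Omdel$, which by symmetry does not depend on $x$;
\item $N_\delta(x,y)$, the expected number of loops in the plane that separate
$x$ from $y$, with the convention $N_\delta(y,y)=0$.
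\end{itemize}

\begin{remark}
A loop may separate $x$ from $\infty$ without winding around $x$: the point
can lie on the loop, or in a fjord whose mouth is too narrow for a lattice
path. Counting these loops is what makes the identities below exact.
\end{remark}

The \emph{sides} of a face are the edges on its boundary. Its \emph{legs} are
the other edges issuing from its vertices. For a function $u$ on edges we set
\begin{equation}\label{laplacian}
\Delta u(f)=\sum_{x\text{ leg of }f}u(x)-\sum_{x\text{ side of }f}u(x).
\end{equation}
The usual Laplacian is written $\nabla^2$.

\subsection{Known results}

We rely on the following four facts.

\begin{itemize}
\item[(A)] \emph{Consequences of the Russo--Seymour--Welsh and BK
inequalities} \cite{Grimmett,Nolin}. The probability of a monochromatic
crossing of an annulus of radii $r\geq\delta$ and $R$ tends to $0$ with $r/R$,
uniformly in $\delta$. The number of loops of diameter at least $\rho>0$ that
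meet a fixed bounded set has a second moment bounded uniformly in $\delta$.

\item[(B)] \emph{Six arms} \cite{SW,Nolin}. There are $C,\eta>0$ such that an
annulus of radii $\delta\leq r\leq R$ is crossed by six disjoint monochromatic
paths, not all of one color, with probability at most $C(r/R)^{2+\eta}$.

\item[(C)] \emph{Color switching} \cite{ADA,SW}. In a topological rectangle,
the probability that a given set of hexagons contains $k$ disjoint
monochromatic crossings between two given opposite sides, with prescribed
colors in prescribed order, does not depend on the colors prescribed.

\item[(D)] \emph{The full scaling limit} \cite{CN1,CN2}. The loops in the
plane converge in law to a countable collection of non-simple closed curves,
$CLE_6$. Along any sequence $\delta\to0$ there is a coupling in which, almost
surely, each limit curve $L$ is the uniform limit of suitably parametrized
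loops $L_\delta$, and these account, for small $\delta$, for all the loops of
diameter at least $\rho$ that meet a given bounded set. A conformal map
between bounded simply connected domains $U$ and $V$ sends the limit curves
contained in $U$ to a collection distributed as those contained in $V$.
\end{itemize}

The last assertion of (D) is the conformal invariance of $CLE_6$ in smooth
subdomains, applied to the curves at positive distance from the boundary, which
do not feel the boundary condition. From (B) and a covering by
$O(\varepsilon^{-2})$ discs we get, for fixed $\rho$ and $R$,
\begin{equation}\label{nosix}
\lim_{\varepsilon\to0}\limsup_{\delta\to0}
\Prob\left[\begin{array}{c}
\text{for some $|w|\leq R$, six arms as in (B)}\\
\text{cross } D(w,\rho)\setminus D(w,\varepsilon)
\end{array}\right]=0 .
\end{equation}
In particular no multiplicities arise in (D): two distinct loops close to the
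same limit curve would create eight arms at one of its double points.

\section{Conformal covariance and main result}

\subsection{Limit of the observables}

Throughout, $\Omega$ is a bounded Jordan domain and $\Omdel$ approximates it.

\begin{theorem}\label{main}
Let $\sigma$ be a non-constant cyclic sequence of five colors, and let
$f_\delta$ be hexagons converging to a point $z\in\Omega$. Then
\[
\lim_{\delta\to0}\delta^{-2}\,\Prob[\Arm(f_\delta,\Omdel)]
=\frac{15\sqrt3}{4\pi}\,\frac{1}{\rad(z,\Omega)^2}.
\]
\end{theorem}

This will follow by taking the Laplacian of the next statement.

\begin{theorem}\label{nesting}
As $\delta\to0$, uniformly on compact subsets of $\Omega$,
\[
H_\delta-h_\delta(1)\longrightarrow\frac{\sqrt3}{4\pi}\log\rad(\cdot,\Omega).
\]
\end{theorem}

\subsection{Formulae}

Take a disc centered at the site, and measure lengths in lattice units. The
probability of five arms of colors $\sigma$ from the neighbors of the origin to
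distance $R$ is then
\[
\Big(\frac{15\sqrt3}{4\pi}+o(1)\Big)\frac1{R^2},
\qquad \frac{15\sqrt3}{4\pi}=2.0674\ldots
\]

A hexagon has area $\frac{\sqrt3}{2}\delta^2$, and the hyperbolic metric of
curvature $-1$ on $\Omega$ has area density $4/\rad^2$. So in the limit the
mean number of five-arm sites of type $\sigma$ is
\[
\frac{15}{8\pi}\quad\text{per unit of hyperbolic area.}
\]
For $\Omega=\Disc$, the mean number of such sites in $D(0,s)$ tends to
$\frac{15}{2}\,\frac{s^2}{1-s^2}$.

The constant $\frac{\sqrt3}{4\pi}$ of Theorem~\ref{nesting} is also the
coefficient of the logarithm in the expected number of clusters crossing a
conformal rectangle \cite{HS}.

\subsection{Open questions}

\subsubsection{What is the size of the error?}
The passage to the limit uses (D) and a monotonicity argument, and gives no
rate. One expects a relative error bounded by a power of $\delta$.

\subsubsection{Does the constant $15/8\pi$ hold on other lattices?}
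Proposition~\ref{liouville} is valid on arbitrary triangulations. It is
natural to expect the same hyperbolic density of five-arm sites whenever the
loops converge to $CLE_6$, for instance in Voronoi percolation, for which
Cardy's formula is proved in \cite{OpenAI}.

\section{Outline of the proof}

There are four steps.
\begin{itemize}
\item We compute $\Delta H_\delta(f)$ exactly. It equals $-\frac12$ times the
probability that five interfaces join $f$ to the boundary in a modified model,
in which an odd number of them leave $f$.
\item By color switching, $\Prob[\Arm(f,\Omdel)]$ is $\frac52$ times this
probability, up to a six-arm error.
\item We show that, after subtraction of constants, $H_\delta$ converges to
$c\log\rad$ and $N_\delta(x,y)$ to $2c\log|x-y|$, with the same unknown $c$.
\item The first step also gives the total mass of $\Delta N_\delta(\cdot,y)$,
and this determines $c$. Theorem~\ref{main} follows in an averaged form, and
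monotonicity in the domain makes it pointwise.
\end{itemize}

\section{Discrete Liouville equation}

We need the main identity on two different graphs, so we prove it in a general
setting. Let $\Gamma$ be a finite graph drawn on the sphere, with all degrees
equal to $1$ or $3$. The vertices of degree $1$ are the \emph{terminals}. We
assume that they are all incident to one face, and that every connected
component of $\Gamma$ contains a terminal.

A \emph{configuration} is a set of edges with even degree at every trivalent
vertex. It consists of disjoint loops and paths between terminals. We choose
it uniformly and denote by $\ell$ its number of loops. A cycle \emph{encloses}
a midpoint $x$ if it meets every path from $x$ to a terminal. Let $H(x)$ be
the expected number of loops that enclose $x$. To \emph{toggle} a set of edges
is to take the symmetric difference with it.

\subsection{Defects}

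Subdivide an edge at its midpoint $x$. A \emph{configuration with a defect at
$x$} is a set of edges of the subdivided graph with degree one at $x$ and even
degree at every trivalent vertex. We write $\Expect^x$ for the uniform average
over these. The following is a variant of \cite[Lemma 2.1]{OpenAI}.

\begin{lemma}\label{defect}
We have $H(x)=\Expect[\ell]-\Expect^x[\ell]$.
\end{lemma}

\begin{proof}
Toggling a path from $x$ to a terminal shows that there are as many
configurations with a defect as without. Fix a cycle $L$. A configuration with
a defect contains a path from $x$ to a terminal that is disjoint from all its
loops. Hence it cannot contain $L$ if $L$ encloses $x$. If $L$ does not enclose
$x$, we toggle a path from $x$ to a terminal that avoids $L$, and see that $L$
has the same probability of being present in the two ensembles. It remains to
sum over $L$.
\end{proof}

\subsection{The Laplacian}

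Call a face $f$ of $\Gamma$ \emph{regular} if its boundary is a cycle
$t_1,\ldots,t_d$, its $d$ legs are distinct, and each leg belongs to some
configuration. Let $\Gamma_f$ be obtained by deleting the sides of $f$, so that
the $t_i$ have degree one in $\Gamma_f$. A set of edges of $\Gamma_f$ with even
degree at every trivalent vertex of $\Gamma_f$ is called an \emph{even} or an
\emph{odd} configuration, according to the parity of the number of legs that it
contains. We write $\Podd$ and $\Eodd$ for the uniform law on odd
configurations.

A \emph{crossing} is a path of $\Gamma_f$ from some $t_i$ to a terminal of
$\Gamma$. An \emph{arc} is a path of $\Gamma_f$ between two of the $t_i$. Let
$n$ be the number of crossings contained in a configuration. It is odd in an
odd configuration.

\begin{proposition}[Discrete Liouville equation]\label{liouville}
For every regular face $f$ with $d$ sides,
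\[
\Delta H(f)=\frac{d-6}{8}-\frac14\,\Eodd\big[(n-3)^+\big].
\]
\end{proposition}

\begin{proof}
Let $x_i$ be the midpoint of the leg at $t_i$, and let $x_i^-$, $x_i^+$ be the
midpoints of the two sides at $t_i$. Every side has two ends, so
Lemma~\ref{defect} gives
\[
\Delta H(f)=-\sum_{i=1}^d D_i,\qquad
D_i=\Expect^{x_i}[\ell]-\tfrac12\Expect^{x_i^-}[\ell]
-\tfrac12\Expect^{x_i^+}[\ell].
\]

Fix $i$. Let $\xi$ be uniform among the sets of edges of $\Gamma$ that have odd
degree at $t_i$ and even degree at the other trivalent vertices. Toggling in
$\xi$ the half-edge from $t_i$ to $x_i$, $x_i^-$ or $x_i^+$ produces a uniform
configuration with a defect at that point. The component of $t_i$ in $\xi$ is
a path to a terminal, or three paths to terminals, or a \emph{lasso}, that is,
a cycle through $t_i$ together with a \emph{tail} from $t_i$ to a terminal.
Toggling does not affect the other components. It turns this one into a set
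containing a loop exactly when it is a lasso and the toggled half-edge begins
its tail. Therefore
\begin{equation}\label{lasso}
D_i=\Prob[\text{lasso, tail starting with the leg}]
-\tfrac12\,\Prob[\text{lasso, tail starting with a side}].
\end{equation}

The restriction $\omega$ of $\xi$ to $\Gamma_f$ is an odd configuration. Each
odd configuration has exactly two extensions $\xi$, which differ by toggling
$\partial f$. So $\omega$ has law $\Podd$. If the leg at $t_i$ belongs to
$\omega$, then $t_i$ has degree three in exactly one of the two extensions.
Otherwise it has degree one in both.

Suppose that $t_i$ has degree three. When we follow $\partial f$ from $t_i$ in
either direction, the sides are at first in $\xi$, and they change state
exactly at the vertices whose leg is in $\omega$. Join all terminals to a point
$o$ by disjoint curves inside their common face. There are three cases.

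\begin{enumerate}
\item \emph{The leg at $t_i$ begins an arc, ending at $t_j$.} This arc and one
of the two portions of $\partial f$ between $t_i$ and $t_j$ bound a disc that
contains neither $f$ nor $o$, and hence no terminal. The legs of $\omega$
strictly inside this portion are paired by arcs, so their number is even. Thus
the side of the portion next to $t_j$ is in $\xi$, and the other side at $t_j$
is not. The strand leaving $t_i$ along this portion can neither leave the disc
nor end in it. It therefore reaches $t_j$ and returns along the arc. We have a
lasso whose tail starts with a side.

\item \emph{The leg at $t_i$ begins a crossing, and $n=1$.} The other two
strands cannot reach a terminal, so they are joined. We have a lasso whose tail
starts with the leg.

\item \emph{The leg at $t_i$ begins a crossing, and $n\geq3$.} Let $t_j$ be the
start of the next crossing around $f$. The two crossings, continued to $o$,
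bound a sector that no arc can leave. So the number of legs of $\omega$
strictly between $t_i$ and $t_j$ is even. As in the first case, the strand
leaving $t_i$ towards $t_j$ reaches $t_j$, and it then follows the second
crossing to a terminal. There is no lasso.
\end{enumerate}

Let $s$ be the number of legs in $\omega$. Exactly $s-n$ of them begin arcs.
Summing \eqref{lasso} over $i$, with a factor $\frac12$ for the choice of the
extension, we find
\[
\sum_i D_i=\tfrac12\,\Eodd\Big[\mathbf 1_{\{n=1\}}-\tfrac12(s-n)\Big].
\]
Each leg belongs to a configuration of $\Gamma$, whose restriction to
$\Gamma_f$ is even. Toggling this restriction shows that the leg is in $\omega$
with probability $\frac12$. Hence $\Eodd[s]=d/2$. Finally, for odd $n\geq1$,
\[
\tfrac12\mathbf 1_{\{n=1\}}+\tfrac14 n=\tfrac34+\tfrac14(n-3)^+ .
\]
So $\sum_iD_i=\frac{6-d}{8}+\frac14\Eodd[(n-3)^+]$, as required.
\end{proof}

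\subsection{Two special cases}

First let $\Gamma$ consist of the edges shared by two hexagons of $\Omdel$. Its
terminals are its vertices on $\partial\Omdel$. As $\Omdel$ is simply
connected, each configuration is the set of occupied edges of exactly two
colorings. A cycle of $\Gamma$ encloses $x$ if and only if it separates $x$
from $\infty$, so $H=H_\delta$. An inner hexagon is a regular face with $d=6$,
and in an odd configuration $n\in\{1,3,5\}$. We obtain:

\begin{corollary}\label{domain}
For an inner hexagon $f$ of $\Omdel$, let $p_\delta(f)=\Podd[n=5]$. Then
\[
p_\delta(f)=-2\,\Delta H_\delta(f).
\]
\end{corollary}

\begin{remark}
If $\Omdel$ consists of $f$ and its six neighbors, then $H_\delta$ equals $0$
on the legs and $\frac1{64}$ on the sides of $f$, while
$p_\delta(f)=\frac6{32}$.
\end{remark}

The second case has a single terminal. It is closely related to the
orthogonality relation of \cite[Proposition 2.2]{OpenAI}.

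\begin{corollary}\label{mass}
Let $y$ be the midpoint of an edge of the honeycomb lattice. Let $\varphi$ be a
finitely supported function on hexagons, equal to $1$ on the four hexagons of
which this edge is a side or a leg. Then
\[
\sum_f\varphi(f)\,\Delta N_\delta(\cdot,y)(f)=\frac32 .
\]
\end{corollary}

\begin{proof}
Take the hexagons within graph distance $k$ of a hexagon containing $y$. Let
$\Gamma_0$ be the graph formed by their edges, with the vertices of degree two
suppressed. It is trivalent and dual to a simple triangulation of the sphere.
Let $\Gamma$ be $\Gamma_0$ with a pendant edge attached at $y$. Regard the
corresponding function $H$ as a function on the edges of $\Gamma_0$, setting
$H(y)=0$.

Every face of $\Gamma_0$ other than the four special hexagons, including the
outer face, is a regular face of $\Gamma$. There is only one terminal, so
$n=1$, and Proposition~\ref{liouville} gives $\Delta H(f)=(d_f-6)/8$ for such a
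face with $d_f$ sides. By Euler's formula these values add up to $-12/8$. On
the other hand, every edge of $\Gamma_0$ is a side of two faces and a leg of
two faces, so the sum of $\Delta H$ over all faces is $0$. Hence the four
special hexagons contribute $\frac32$. For large $k$ it follows that
$\sum_f\varphi(f)\Delta H(f)=\frac32$.

Now let $k\to\infty$. A loop separating $x$ from $y$ meets a fixed path from
$x$ to $y$. The number of loops meeting this path is at most its number of
vertices, and in the plane they are almost surely finite. So
$H(x)\to N_\delta(x,y)$ by dominated convergence.
\end{proof}

\section{Color switching}

We now return from odd configurations to ordinary colorings. Let $f$ be an
inner hexagon of $\Omdel$, and let $\mathcal S$ be the event that $f$ has six
disjoint arms, not all of one color.

\begin{proposition}\label{switch}
For every non-constant $\sigma$,
\[
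0\leq\tfrac52\,p_\delta(f)-\Prob[\Arm(f,\Omdel)]\leq2\,\Prob[\mathcal S].
\]
\end{proposition}

\begin{proof}
Let $M$ be the number of hexagons of the annulus $\Omdel\setminus f$. Even
configurations of $\Gamma_f$ correspond to colorings of the annulus up to a
global flip. So there are $2^{M-1}$ of them, and toggling a crossing shows that
there are as many odd ones. We use the usual planar picture. If a coloring has
arms of both colors, then it has occupied crossings. These cut the annulus into
sectors that are alternately black and white. Each sector contains an arm of
its own color and no arm of the other.

For a crossing $\gamma$, let $R_\gamma$ be the set of hexagons of the annulus
that have no edge on $\gamma$. Let $q_\gamma$ be the probability that
$R_\gamma$ contains three disjoint arms of prescribed colors, in
counterclockwise order starting from $\gamma$. The annulus cut along $\gamma$
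is a topological rectangle, so by (C) the number $q_\gamma$ does not depend on
the colors prescribed.

\emph{Odd configurations.} Those that contain $\gamma$ are in bijection with
the colorings in which all hexagons along $\gamma$ are black: to such a
coloring we associate its occupied edges together with $\gamma$. We have $n=5$
exactly when the coloring has four occupied crossings, that is, when $R_\gamma$
contains arms colored white, black, white. Summing over $\gamma$,
\begin{equation}\label{oddcount}
5\,p_\delta(f)=\sum_\gamma q_\gamma\,2^{|R_\gamma|-(M-1)}.
\end{equation}

\emph{Colorings.} Since $\sigma$ is not constant, it can be written as a word
$w_1\ldots w_5$ with $w_1$ black and $w_5$ white. Let $Y$ be the number of
crossings $\gamma$ such that the hexagons on the counterclockwise side of
$\gamma$ are black, those on its clockwise side are white, and $R_\gamma$
contains disjoint arms of colors $w_2,w_3,w_4$ in this order. If $q_\gamma>0$,
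a path in $R_\gamma$ separates the two sides of $\gamma$ in the cut annulus, so
no hexagon lies on both sides. Hence, by \eqref{oddcount},
\begin{equation}\label{evencount}
\Expect[Y]=\sum_\gamma q_\gamma\,2^{|R_\gamma|-M}=\tfrac52\,p_\delta(f).
\end{equation}

We claim that $\{Y\geq1\}=\Arm(f,\Omdel)$. If $\gamma$ is counted by $Y$, its
two sides supply the first and the fifth arm. Conversely, take five arms of
colors $w_1,\ldots,w_5$. Between the fifth and the first there is an occupied
crossing $\gamma$ with black on its counterclockwise side. The three middle
arms are separated from $\gamma$ by the first and the fifth, so they lie in
$R_\gamma$.

Since $f$ has six legs, $Y\leq3$. It remains to show that $Y\leq1$ outside
$\mathcal S$. Suppose that $Y\geq1$ and that $\mathcal S$ fails. Let $m_i\geq1$
be the largest number of disjoint arms in the $i$-th sector. Then
$\sum m_i=5$, and every family of five disjoint arms has exactly $m_i$ of them
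in the $i$-th sector. So the words read from two different occupied crossings
differ by a non-trivial cyclic shift. As $5$ is prime and $w$ is not constant,
they cannot both be $w$. Thus
$0\leq Y-\mathbf 1_{\Arm}\leq2\cdot\mathbf 1_{\mathcal S}$, and
\eqref{evencount} concludes the proof.
\end{proof}

\section{Scaling limit}

A curve of the limit in (D) is said to \emph{separate} two points if they lie
in different components of its complement in the Riemann sphere. By (A), a
fixed point almost surely lies on none of these curves.

\subsection{Fjords}

Our observables are sensitive to the microscopic width of a fjord. We first
check that a fjord which is closed in the limit is already closed on the
lattice. This is the usual consequence of the six-arm bound, cf.\
\cite{CN1,Werner}.

\begin{lemma}\label{fjord}
Let $x_\delta\to x$ and $y_\delta\to y$ be midpoints of edges, with $x\neq y$;
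we also allow $y_\delta=y=\infty$. In the coupling of (D), for each curve $L$
in a measurable enumeration of the limit,
\[
\mathbf 1_{\{L_\delta\text{ separates }x_\delta\text{ from }y_\delta\}}
\longrightarrow
\mathbf 1_{\{L\text{ separates }x\text{ from }y\}}
\quad\text{in probability.}
\]
\end{lemma}

\begin{proof}
If $L$ does not separate $x$ from $y$, they are joined by a path at positive
distance from $L$. A lattice approximation of this path avoids $L_\delta$ for
small $\delta$.

Suppose that $L:[0,1]\to\mathbb C$ separates them. Let
$g(\zeta)=(\zeta-x)/(\zeta-y)$, or $g(\zeta)=\zeta-x$ if $y=\infty$, and let
$\theta$ be a continuous logarithm of $g\circ L$ on $[0,1]$. If
$\theta(1)\neq\theta(0)$, then $x_\delta$ and $y_\delta$ are on different sides
of $L_\delta$ for small $\delta$, and we are done.

Assume that $\theta(1)=\theta(0)$. By Eilenberg's criterion \cite{Eilenberg},
$g$ has no continuous logarithm on a compact set that separates $x$ from $y$.
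So there are $s<t$ with $L(s)=L(t)=:w$ and $\theta(s)\neq\theta(t)$. Let
$2\rho$ be the distance from $w$ to $\{x,y\}$. The times $s$ and $t$ split $L$
into two closed curves, along each of which $g$ has non-zero winding. Hence
both leave $D(w,2\rho)$. Fix $\varepsilon<\rho/10$ and let $B$ be the closure
of $D(w,\varepsilon)$. For small $\delta$, the loop $L_\delta$ crosses the
annulus $D(w,\rho)\setminus B$ at least four times. Moreover $x_\delta$ and
$y_\delta$ lie in different components of the complement of $L_\delta\cup B$.

Now suppose that some simple lattice path joins $x_\delta$ to $y_\delta$ and
avoids $L_\delta$. It has to meet $B$. Before its first and after its last
visit to $B$ it makes two traversals of the annulus, which lie in different
components of the complement of $L_\delta\cup B$. Each of the two sectors
between them must therefore be crossed by $L_\delta$. Choose four traversals by
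$L_\delta$, at least one in each of these two sectors. The six traversals cut
the annulus into six sectors, each having a piece of $L_\delta$ on one of its
sides. The hexagons along these pieces give six disjoint monochromatic
crossings of $D(w,\rho/2)\setminus D(w,2\varepsilon)$. If we use both sides of
one of the pieces, the crossings are not all of one color.

The quantities $w$ and $\rho$ depend only on $L$, and $\varepsilon$ is
arbitrarily small. By \eqref{nosix}, the probability that such a lattice path
exists tends to $0$.
\end{proof}

\subsection{Logarithms}

\begin{proposition}\label{logs}
There are constants $c$ and $c'$ such that the following holds for every
$r>0$, as $\delta\to0$.
\begin{enumerate}
\item If $x_\delta\to x\in\Omega$ and $r<\mathrm{dist}(x,\partial\Omega)$, then
\[
H_\delta(x_\delta)-h_\delta(r)\to c\log\frac{\rad(x,\Omega)}{r}.
\]
Also $h_\delta(1)-h_\delta(r)\to c\log(1/r)$ if $r<1$.
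\item If $x_\delta\to x$, $y_\delta\to y$ and $|x-y|\geq3r$, then
\[
N_\delta(x_\delta,y_\delta)-2h_\delta(r)\to2c\log\frac{|x-y|}{r}+c'.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We first compute in the continuum, by the restriction argument of
\cite{Werner}. For a bounded simply connected domain $U\supset D(x,r)$, let
$m(x,r,U)$ be the expected number of limit curves that separate $x$ from
$\infty$ and are contained in $U$ but not in $D(x,r)$. It is finite by (A). By
scale invariance, the non-negative function $t\mapsto m(0,e^{-t},\Disc)$ is
additive, so it equals $ct$ for some $c$. It follows that
$m(x,r,U)+c\log r$ does not depend on $r$.

Let $\Phi:\Disc\to U$ be conformal with $\Phi(0)=x$. By (D), the expected
number of separating curves that are contained in $U$ but not in
$\Phi(s\Disc)$ is $c\log(1/s)$. As $s\to0$, the set $\Phi(s\Disc)$ lies between
two discs of center $x$ and radii $s\rad(x,U)(1+o(1))$. Therefore
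\begin{equation}\label{restriction}
m(x,r,U)=c\log\frac{\rad(x,U)}{r}.
\end{equation}
This is continuous in $r$. So for fixed $r$, almost surely no separating curve
has maximal distance from $x$ exactly $r$.

The difference $H_\delta(x_\delta)-h_\delta(r)$ is the expected number of loops
in the interior of $\Omdel$ that separate $x_\delta$ from $\infty$ and are not
contained in $D(x_\delta,r)$. These loops have diameter at least $r/2$, so by
(A) their number is uniformly integrable. Lemma~\ref{fjord} and (D) show that
every limit point of the difference lies between $m(x,r,\Omega)$ and
$m(x,r,U)$, for every Jordan domain $U\supset\bar\Omega$. Let $U$ be bounded by
a level line of the conformal map of the exterior of $\Omega$, and let this
line approach $\partial\Omega$. Carath\'eodory's kernel theorem gives
$\rad(x,U)\to\rad(x,\Omega)$, and the first limit follows from
\eqref{restriction}. The same argument, with $D(x_\delta,1)$ in place of the
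interior of $\Omdel$, gives the limit of $h_\delta(1)-h_\delta(r)$.

For the second assertion, note that a loop contained in $D(x_\delta,r)$
separates $x_\delta$ from $y_\delta$ if and only if it separates $x_\delta$
from $\infty$, and similarly at $y_\delta$. So
$N_\delta(x_\delta,y_\delta)-2h_\delta(r)$ is the expected number of loops that
separate $x_\delta$ from $y_\delta$ and lie in neither of the two discs. Such a
loop separates one of the two points from $\infty$, so its diameter is at least
$r/2$. It also meets a shortest lattice path between them. By (A), (D) and
Lemma~\ref{fjord}, the expectation converges to its continuum analogue
$G(x,y,r)$. Invariance under similarities shows that $G$ depends only on
$|x-y|/r$. For $r'<r$, formula \eqref{restriction} gives
$G(x,y,r')-G(x,y,r)=2c\log(r/r')$. Hence $G$ has the stated form.
\end{proof}

Since the sequences $x_\delta$ and $y_\delta$ are arbitrary, these limits are
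uniform on compact sets.

\section{Normalization and conclusion}

\begin{lemma}\label{parts}
Let $\varphi$ be smooth and compactly supported. Let $u_\delta$ be functions on
edges and $k_\delta$ constants such that $u_\delta-k_\delta$ converges
uniformly to a continuous function $u$ on a neighborhood of the support of
$\nabla\varphi$. Then
\[
\sum_f\varphi(f)\,\Delta u_\delta(f)\longrightarrow
\frac{\sqrt3}{2}\int u\,\nabla^2\varphi .
\]
\end{lemma}

\begin{proof}
As $\Delta$ vanishes on constants, we may take $k_\delta=0$. Consider an edge
with midpoint $x$, unit tangent $\tau$ and unit normal $\nu$. It is a leg of
the hexagons centered at $x\pm\frac{\sqrt3}{2}\delta\tau$ and a side of those
centered at $x\pm\frac12\delta\nu$. By \eqref{laplacian} and Taylor's formula,
the coefficient of $u_\delta(x)$ in the sum is
\[
\delta^2\Big(\tfrac34\,\partial_\tau^2\varphi(x)
-\tfrac14\,\partial_\nu^2\varphi(x)\Big)+O(\delta^4).
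\]
It is zero if $x$ is at distance more than $\delta$ from the support of
$\nabla\varphi$. The edges of each of the three directions have density
$2/(\sqrt3\,\delta^2)$. Summed over the three directions, $\partial_\tau^2$ and
$\partial_\nu^2$ both give $\frac32\nabla^2$. The limit is therefore
$\frac{2}{\sqrt3}\cdot\frac34\int u\,\nabla^2\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nesting}]
By Proposition~\ref{logs} we only have to identify $c$. Let $y_\delta\to0$, and
let $\varphi$ be smooth, compactly supported and equal to $1$ near $0$. Apply
Lemma~\ref{parts} to $u_\delta=N_\delta(\cdot,y_\delta)$, using the second part
of Proposition~\ref{logs} with a small $r$. By Corollary~\ref{mass},
\[
\frac32=\frac{\sqrt3}{2}\cdot2c\int\log|x|\;\nabla^2\varphi(x)\,\mathrm dx
=2\sqrt3\,\pi c .
\]
Hence $c=\frac{\sqrt3}{4\pi}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
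If $\Phi:\Disc\to\Omega$ is conformal, then
$\rad(\Phi(\zeta),\Omega)=|\Phi'(\zeta)|(1-|\zeta|^2)$. This gives Liouville's
equation
\[
\nabla^2\log\rad(\cdot,\Omega)=-\frac{4}{\rad(\cdot,\Omega)^2}.
\]
By Corollary~\ref{domain}, Proposition~\ref{switch} and (B),
\[
\Prob[\Arm(f,\Omdel)]=-5\,\Delta H_\delta(f)+O(\delta^{2+\eta}),
\]
uniformly for $f$ in a compact subset of $\Omega$. Let $\varphi$ be smooth with
compact support in $\Omega$. Theorem~\ref{nesting}, Lemma~\ref{parts} and two
integrations by parts yield
\begin{equation}\label{weak}
\sum_f\varphi(f)\,\Prob[\Arm(f,\Omdel)]\longrightarrow
5\cdot\frac{\sqrt3}{2}\cdot\frac{\sqrt3}{4\pi}
\int\frac{4\varphi}{\rad(\cdot,\Omega)^2}
=\frac{15}{2\pi}\int\frac{\varphi}{\rad(\cdot,\Omega)^2}.
\end{equation}

It remains to remove the averaging. The five-arm event is monotone in the
domain, since an arm in a larger domain can be stopped when it first touches
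the boundary of a smaller one. Let $\Omega^-$ be a Jordan domain containing $z$
whose closure lies in $\Omega$, and let $\Omega^-_\delta$ approximate it. Take
$\varepsilon>0$ small. For small $\delta$ and every hexagon $f$ in
$D(z,\varepsilon)$, the lattice translation that takes $f$ to $f_\delta$ maps
$\Omega^-_\delta$ into $\Omdel$. Therefore
\[
\Prob[\Arm(f_\delta,\Omdel)]\leq\Prob[\Arm(f,\Omega^-_\delta)].
\]
Multiply by $\varphi(f)$, where $\varphi\geq0$ is smooth, supported in
$D(z,\varepsilon)$ and of integral $1$, and sum over $f$. Since
$\frac{\sqrt3}{2}\delta^2\sum_f\varphi(f)\to1$, formula \eqref{weak} for
$\Omega^-$ gives
\[
\limsup_{\delta\to0}\delta^{-2}\,\Prob[\Arm(f_\delta,\Omdel)]
\leq\frac{15\sqrt3}{4\pi}\int\frac{\varphi}{\rad(\cdot,\Omega^-)^2}.
\]
Let $\varepsilon\to0$, and then let $\Omega^-$ increase to $\Omega$. This
proves the upper bound. The same comparison with a Jordan domain
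$\Omega^+\supset\bar\Omega$ shows that the lower limit is at least
$\frac{15\sqrt3}{4\pi}\rad(z,\Omega^+)^{-2}$. As in the proof of
Proposition~\ref{logs}, $\rad(z,\Omega^+)$ can be taken arbitrarily close to
$\rad(z,\Omega)$, and the theorem follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADA} M. Aizenman, B. Duplantier, A. Aharony, \emph{Path-crossing
exponents and the external perimeter in 2D percolation}, Phys. Rev. Lett. 83
(1999), 1359--1362.

\bibitem{CN1} F. Camia, C. M. Newman, \emph{Two-dimensional critical
percolation: the full scaling limit}, Comm. Math. Phys. 268 (2006), 1--38.

\bibitem{CN2} F. Camia, C. M. Newman, \emph{$SLE_6$ and $CLE_6$ from critical
percolation}, in \emph{Probability, geometry and integrable systems}, MSRI
Publ. 55, Cambridge University Press, 2008, 103--130.

\bibitem{DGLZ} H. Du, Y. Gao, X. Li, Z. Zhuang, \emph{Sharp asymptotics for arm
probabilities in critical planar percolation}, Comm. Math. Phys. 405 (2024).

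\bibitem{Eilenberg} S. Eilenberg, \emph{Transformations continues en
circonf\'erence et la topologie du plan}, Fund. Math. 26 (1936), 61--112.

\bibitem{GPS} C. Garban, G. Pete, O. Schramm, \emph{Pivotal, cluster, and
interface measures for critical planar percolation}, J. Amer. Math. Soc. 26
(2013), 939--1024.

\bibitem{Grimmett} G. Grimmett, \emph{Percolation}, second edition, Springer,
1999.

\bibitem{HS} C. Hongler, S. Smirnov, \emph{Critical percolation: the expected
number of clusters in a rectangle}, Probab. Theory Related Fields 151 (2011),
735--756.

\bibitem{KSZ} H. Kesten, V. Sidoravicius, Y. Zhang, \emph{Almost all words are
seen in critical site percolation on the triangular lattice}, Electron. J.
Probab. 3 (1998), no. 10.

\bibitem{KS} M. Khristoforov, S. Smirnov, \emph{Percolation and $O(1)$ loop
model}, arXiv:2111.15612.

\bibitem{Nolin} P. Nolin, \emph{Near-critical percolation in two dimensions},
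Electron. J. Probab. 13 (2008), 1562--1623.

\bibitem{OpenAI} OpenAI, \emph{Cardy's formula for critical Poisson--Voronoi
percolation}, preprint, September 2026, github.com/openai/math.

\bibitem{Schramm} O. Schramm, \emph{Conformally invariant scaling limits: an
overview and a collection of problems}, Proceedings of the International
Congress of Mathematicians (Madrid, 2006), vol. I, 513--543.

\bibitem{Smirnov} S. Smirnov, \emph{Critical percolation in the plane:
conformal invariance, Cardy's formula, scaling limits}, C. R. Acad. Sci. Paris
S\'er. I Math. 333 (2001), 239--244.

\bibitem{SW} S. Smirnov, W. Werner, \emph{Critical exponents for
two-dimensional percolation}, Math. Res. Lett. 8 (2001), 729--744.

\bibitem{Werner} W. Werner, \emph{The conformally invariant measure on
self-avoiding loops}, J. Amer. Math. Soc. 21 (2008), 137--169.

\end{thebibliography}
\end{document}
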